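\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\pr}{\operatorname{pr}}

\begin{document}

\title[Singular sets of positive measure]
{Carnot geodesics and time-optimal trajectories with singular sets of positive measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Sussmann proved that a length minimiser of a real-analytic sub-Riemannian structure is analytic on an open dense set of times. Whether this set has full measure has remained open. We show that it need not, even in a Carnot group of rank two: there are pairs of points such that \emph{every} minimiser joining them fails to be smooth on a set of positive measure. This set can fill any proportion less than one of the time interval.

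The same construction answers in the negative Agrachev's question whether countably many switchings suffice for time-optimal control of an analytic single-input system.

The proof adapts the selection of bumps by which Lerario, Rizzi and Tiberio, and then Wang and Zelenko, contradicted the Sard conjecture. Their flat coefficient is replaced by a polynomial differential equation whose bumps are forced to sit at the rational numbers.
\end{abstract}

\maketitle

\section{Introduction}

Let $\gamma$ be a curve in a manifold, defined on $[0,T]$. Its \emph{singular set of order $m$} is the closed set
\[
\Sing_m(\gamma):=\{t\in[0,T]:\ \gamma\text{ is of class $C^m$ on no neighbourhood of }t\}.
\]
Two theorems of Sussmann restrict these sets for real-analytic problems. An arclength minimiser of an analytic sub-Riemannian structure is analytic on an open dense set \cite{S14}. If an analytic system
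\begin{equation}\label{eq:affine}
\dot w=X(w)+v\,Y(w),\qquad |v|\le1,
\end{equation}
can be steered from one point to another, then this can be done by a control that is analytic on an open dense set \cite{S86}. Neither theorem bounds the cardinality or the measure of the exceptional set. Agrachev \cite[Problem~I]{Agr} asks whether two points joined by a time-optimal trajectory of an analytic system \eqref{eq:affine} are always joined by one with at most countably many switching points, that is, points of non-smoothness.

Fuller's example \cite{Fuller} shows that infinitely many switchings may be needed, and Boarotto and Sigalotti \cite{BS} proved countability for generic smooth systems. Sub-Riemannian minimisers have no corners \cite{HL}, and on analytic three-manifolds they are analytic outside a finite set \cite{BFPR}. The first non-smooth minimiser, singular at an endpoint, was found in \cite{CJMRSSS}. Rossi, Schiavoni Piazza and Socionovo \cite{RSS} obtained an interior singularity. Cavallucci, Le Donne and Nicolussi Golo \cite{CLN} found a Carnot geodesic that is not $C^2$. To our knowledge, no minimiser with an uncountable singular set was known. We show that in both settings a singular set of nearly full measure can be unavoidable.

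Our starting point is the counterexample to the Sard conjecture of Lerario, Rizzi and Tiberio \cite{LRT} and its equiregular version by Wang and Zelenko \cite{WZ}, both modelled on an example of Kupka \cite{Kupka}. There a curve is confined to a set $\{y(y-a(x))=0\}$, where $a$ is a sum of infinitely many bumps. The curve takes or skips each bump independently, and the vertical coordinates add up the contributions of the bumps taken. We use the same mechanism, with bumps that are dense but have small total length. Taking a bump is made profitable, so an optimal curve has to take a dense family of them. As explained in \cite[Appendix~B]{WZ}, an analytic zero set in the plane cannot carry accumulating bumps. We therefore work in a space of jets.

\subsection*{The construction}

Fix $\sigma\in(0,\frac14]$. For integers $q\ge q_0$ and $0\le p\le q$ put
\[
I_{p,q}:=\Bigl(\frac pq-\frac1{q^3},\ \frac pq+\frac1{q^3}\Bigr).
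\]
The integer $q_0$ exceeds an absolute constant and is so large that the lengths of these intervals add up to at most $\sigma$. In particular they lie in $[-\sigma/4,1+\sigma/4]$. We write $j^ry=(y,y',\dots,y^{(r)})$.

\begin{theorem}[Section~\ref{sec:stability}]\label{thm:A}
There is an integer $r$ with the following property. For every $k>r$ there are a polynomial $P\ge0$ on $\R^{r+2}$, of degree bounded independently of $k$ and $\sigma$, and a countable family of nonnegative functions $b\in C^{2k+2}_c(\R)$, called bumps, such that:
\begin{enumerate}
\item[(i)] the sets $\{b>0\}$ are exactly the intervals $I_{p,q}$;
\item[(ii)] a function $y\in C^r_c(\R)$ satisfies $P(x,j^ry)=0$ if and only if it is a finite or countable sum of multiples of bumps with pairwise disjoint intervals.
\end{enumerate}
\end{theorem}

On $\R^{k+4}$, with coordinates $(x,y_0,\dots,y_k,z_1,z_2)$, define the polynomial vector fields
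\begin{equation}\label{eq:frame}
X=\partial_x+\sum_{j<k}y_{j+1}\partial_{y_j}+y_0\,\partial_{z_1}+P(x,y_0,\dots,y_r)\,\partial_{z_2},
\qquad Y=\partial_{y_k}.
\end{equation}
The coordinate $z_2$ enforces the equation, and $z_1$ records the area under the bumps taken. Let $w_0$ be the point with $x=-\sigma$ and all other coordinates zero.

\begin{theorem}[Subsection~\ref{sec:control}]\label{thm:B}
For the system \eqref{eq:affine} with the fields \eqref{eq:frame}, there is a point $w_1$ reachable from $w_0$ such that every trajectory $\gamma:[0,T]\to\R^{k+4}$ from $w_0$ to $w_1$ is time-optimal and satisfies
\[
|\Sing_1(\gamma)|\ge(1-3\sigma)T.
\]
\end{theorem}

\begin{theorem}[Section~\ref{sec:final}]\label{thm:C}
There are integers $s_0$ and $m$ with the following property. Let $\G$ be a free Carnot group of rank at least two and step at least $s_0$, with a left-invariant sub-Riemannian metric. For every $\sigma\in(0,\frac14]$ there is $g\in\G\setminus\{1\}$ such that every arclength minimiser $\gamma:[0,T]\to\G$ from $1$ to $g$ satisfies
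\[
|\Sing_m(\gamma)|\ge(1-3\sigma)T.
\]
\end{theorem}

By Sussmann's theorem the factor $1-3\sigma$ in Theorem~\ref{thm:C} cannot be replaced by $1$. The integers $r$, $s_0$ and $m$ are large, and we do not optimise them. In particular, Theorem~\ref{thm:C} does not address the $C^1$ regularity of minimisers.

\subsection*{The two obstacles, and how they are removed}

A polynomial differential equation can have compactly supported solutions that may be glued freely. This is the principle of Rubel's universal equation \cite{Rubel}. Such bumps, however, come in continuous families, and finitely many of them can cover an interval. We need a discrete family.

On a bump, $\Phi=y'/(my)$ runs from $+\infty$ to $-\infty$. Hence $W=2\Phi/(1+\Phi^2)$ must attain both $1$ and $-1$. Our equation says that $W$ belongs to an explicit family of exponential polynomials with two frequencies. A member of the family attains these values in the right order only if both oscillations complete a whole number of periods between two marked points. These two conditions are $q\in\mathbb Z$ and $p\in\mathbb Z$.

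The second obstacle is that a horizontal curve may move backwards in $x$, and then $z_2=0$ no longer forces $P=0$. This also happens in \cite{CJMRSSS}, where the integral of a square is likewise used to confine a minimiser. Backtracking by $\rho$ costs length of order $\rho$. Because the chain of integrators in \eqref{eq:frame} is long, it violates the equation only by a high power of $\rho$. A stability estimate, with exponents independent of $k$, shows that the resulting gain is $O(\rho^2)$.

\subsection*{Organisation}

Section~\ref{sec:lifts} treats horizontal curves of \eqref{eq:frame}. Sections~\ref{sec:equation} and~\ref{sec:bumps} construct $P$ and the bumps. Section~\ref{sec:stability} proves the stability estimate and Theorems~\ref{thm:A} and~\ref{thm:B}, and Section~\ref{sec:final} proves Theorem~\ref{thm:C}.

The letter $A\ge1$ denotes absolute constants, independent of $k$ and $\sigma$. The letter $C$ denotes constants that may depend on $k$ and $q_0$. Both may change from line to line, while $A_0,A_1,A_2$ are fixed. We put $m:=12k$.

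\section{Jet lifts over the plane}\label{sec:lifts}

In this section $k>r$ and $P=\sum_iP_i^2$, where the $P_i$ are finitely many polynomials in $(x,y_0,\dots,y_r)$, each divisible by $y_0$. A \emph{horizontal curve} solves $\dot\gamma=uX+vY$ and has length $\int\sqrt{u^2+v^2}\,dt$. It is determined by its initial point and its projection to the $(x,y_k)$-plane. To \emph{follow the graph} of a function $y$ means to take $u=1$ and $y_j=y^{(j)}(x)$.

\begin{lemma}[Passage to a Carnot group]\label{lem:carnot}
There is $s_0$, depending only on $k$ and on a bound for $\deg P$, with the following property. Let $\G$ be as in Theorem~\ref{thm:C}, and let $\Sigma\subset\R^{k+4}$ be a closed set reached by a horizontal curve from $w_0$. Then there are $g\in\G$ and a smooth map $\pr:\G\to\R^{k+4}$ that sends every arclength minimiser from $1$ to $g$ to a shortest horizontal curve from $w_0$ to $\Sigma$, parametrised by arclength.
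\end{lemma}

\begin{proof}
Give $x,y_j,z_1$ the weights $1$, $k+1-j$, $k+2$. Give $z_2$ a weight $s_0\ge k+2$ larger than the weighted degree of $P$. Both $X$ and $Y$ lower the weighted degree of every polynomial. They therefore generate a nilpotent Lie algebra of complete vector fields, of step at most $s_0$.

Send the first two vectors of an orthonormal basis of the first layer of $\G$ to $X,Y$, and the others to zero. This homomorphism integrates to a right action of $\G$. Let $\pr$ be the orbit map of $w_0$. It sends horizontal curves to horizontal curves without increasing speed, and every horizontal curve from $w_0$ has a lift of the same length. It suffices to take for $g$ a point of the closed set $\pr^{-1}(\Sigma)$ nearest to $1$.
\end{proof}

The next lemma replaces a curve that backtracks by a function.

\begin{lemma}[Straightening]\label{lem:straight}
Let $\gamma:[0,T]\to\R^{k+4}$, $T\le2$, be an arclength horizontal curve from $w_0$ to a point with $x\ge1$ and $y_0=\dots=y_k=z_2=0$. Put
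\[
\rho:=\int_0^T\max(-u,0)\,dt,\qquad
y(\xi):=\int_0^T\frac{(\xi-x(t))_+^k}{k!}\,v(t)\,dt .
\]
Then:
\begin{enumerate}
\item[(i)] $y\in C^{k-1,1}(\R)$ is supported in $[-3,3]$, $|y^{(k)}|\le2$, and $\int y=z_1(T)$;
\item[(ii)] $|y^{(j)}(x(t))-y_j(t)|\le2\rho^{k-j}$ for $0\le j<k$;
\item[(iii)] $|P_i(x,j^ry)|\le C\rho^{(k-r)/3}$ on $\R$;
\item[(iv)] $\int_0^T\varphi(x(t))v(t)\,dt=(-1)^{k+1}\int\varphi^{(k+1)}y$ for $\varphi\in C_c^{k+1}(\R)$.
\end{enumerate}
\end{lemma}

\begin{proof}
With $y_{-1}:=z_1$, differentiation shows that
\begin{equation}\label{eq:taylor}
y_j(t)=\int_0^t\frac{(x(t)-x(t'))^{k-j}}{(k-j)!}\,v(t')\,dt',\qquad -1\le j\le k.
\end{equation}
Since $y_0(T)=\dots=y_k(T)=0$, the polynomial $\xi\mapsto\int_0^T(\xi-x(t))^{k+1}v\,dt/(k+1)!$ is the constant $z_1(T)$. For $\xi\ge\max x$ it equals $\int_{-\infty}^\xi y$. This gives (i), and shows that $y$ is supported in $[x(0)-\rho,x(T)+\rho]$.

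For $t'\le t''$ we have $x(t')\le x(t'')+\rho$. So the integrands for $y^{(j)}(x(t))$ and for \eqref{eq:taylor} differ only where $|x(t)-x(t')|\le\rho$. This gives (ii).

The functions $p_i(x)=P_i(x,j^ry(x))$ are bounded and Lipschitz with constant $C$. By (ii),
\[
\int_{x(0)}^{x(T)}\sum_ip_i^2\,dx=\int_0^T\sum_ip_i(x(t))^2u\,dt\le z_2(T)+C\rho^{k-r}=C\rho^{k-r}.
\]
Hence $|p_i|^3\le C\rho^{k-r}$ on $[x(0),x(T)]$. Outside this interval $|p_i|\le C|y|\le C\rho^k$. This proves (iii). Finally, (iv) follows from Fubini's theorem and Taylor's formula.
\end{proof}

\section{The equation and its basic properties}\label{sec:equation}

\subsection{Profiles}

The parameters are two angles $\phi_1,\phi_2$ and a point $(c,e_1,e_2)\in\R^3$ with $e_2^2=c(1-c)$. Set
\[
\begin{gathered}
q:=q_0+e_1^2,\qquad \ell:=q^{-3},\qquad \omega_1:=\pi\sqrt7\,q^4,\qquad\omega_2:=(c+2)\,\omega_1,\\
s:=x-c,\qquad \tau:=s/\ell,\qquad I:=(c-\ell,c+\ell),\qquad\zeta_j:=e^{i(\omega_jx+\phi_j)} .
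\end{gathered}
\]
Thus $c\in[0,1]$, and $q\ge q_0$ is for now a real number. Put
\[
M:=1-\tfrac1{16}\bigl(|\zeta_1-1|^2+|\zeta_2-1|^2\bigr)\in[\tfrac12,1],\qquad
Q:=\beta\,\tau(1-\tau^2)^3,
\]
where $\beta$ is chosen so that $Q=1$ at $\tau=7^{-1/2}$. On $\bar I$ the function $|Q|$ attains its maximum exactly at the two \emph{marked points} $\tau=\pm7^{-1/2}$, and both maxima are nondegenerate.

We shall recover the frequencies by Prony's classical method, which divides by a Hankel determinant. Write $\partial=d/dx$.

\begin{lemma}\label{lem:hankel}
Let $G:=\partial^{16}(QM)$, $H:=\det(G^{(i+j)})_{0\le i,j\le31}$ and
\[
\chi(\xi):=(\xi^2+\omega_1^2)^8(\xi^2+\omega_2^2)^8.
\]
Then $\chi(\partial)G=0$. Moreover, $H\chi(0)$ is a nonzero absolute constant times a fixed monomial $\Theta$ in $q$, $\omega_1\omega_2$ and $\omega_2^2-\omega_1^2$.
\end{lemma}

\begin{proof}
We have $G=\sum_\nu G_\nu$, where $\nu\in\{\pm i\omega_1,\pm i\omega_2\}$ and $G_\nu$ is $e^{\nu x}$ times a polynomial of degree seven. So $\chi(\partial)G=0$. For $\nu=\pm i\omega_j$, the function $g_\nu:=(\partial-\nu)^7G_\nu$ is a nonzero absolute constant times $q^{21}\omega_j^{16}\zeta_j^{\pm1}$.

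The Hankel matrix represents the bilinear form $(f_1,f_2)\mapsto (f_1f_2)(\partial)G(x)$ on $\mathbb C[\xi]/(\chi)$ in the monomial basis. Use instead, as coordinates, the Taylor coefficients of orders $0,\dots,7$ at the four roots. The matrix becomes block diagonal. Each block is anti-triangular of size eight, with anti-diagonal entries $g_\nu$. The change of coordinates is a confluent Vandermonde matrix. Hence
\[
H=\pm\prod_\nu g_\nu^8\prod_{\{\nu,\nu'\}}(\nu-\nu')^{128}.
\]
The factors $\zeta_j^{\pm1}$ cancel, and $\prod_{\{\nu,\nu'\}}(\nu-\nu')=\pm4\omega_1\omega_2(\omega_2^2-\omega_1^2)^2$.
\end{proof}

\begin{definition}[Profiles]
Put $h:=\Theta^{16}\ge1$ and $S:=s^4+e_1s+e_2$. The \emph{profile} with the given parameters is the function of $x\in\R$
\begin{equation}\label{eq:W}
W:=-\tau(1-\tau^2)N,\qquad
N:=\beta(1-\tau^2)^2M+\frac{\ell}{36}(1-7\tau^2)^2\Bigl(1+\frac{\ell^6S^2}{h}\Bigr).
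\end{equation}
It is \emph{resonant} if $\zeta_1=\zeta_2=1$ at both marked points.
\end{definition}

The main term of $W$ is $-QM$. The second term of $N$ fixes the slope of $W$ at the ends of $I$. Its small correction $\ell^6S^2/h$ stores the parameters in the top coefficients of a polynomial.

Between the marked points, the arguments of $\zeta_1$ and $\zeta_2$ increase by $2\pi q$ and $2\pi q(c+2)$. So resonance requires $q$ and $qc$ to be integers, and it then determines $\phi_1,\phi_2$. The intervals of resonant profiles are therefore exactly the $I_{p,q}$. Each carries at most four resonant profiles, according to the signs of $e_1,e_2$.

\begin{lemma}\label{lem:profile}
Every profile vanishes exactly at $c-\ell,c,c+\ell$. Its signs on the four complementary intervals are $-,+,-,+$. On $\bar I$ we have $|S|\le1$, $N\ge\ell/A$ and
\begin{equation}\label{eq:gap}
1-|W|\ge A^{-1}\bigl((1-7\tau^2)^2+|\zeta_1-1|^2+|\zeta_2-1|^2\bigr).
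\end{equation}
\end{lemma}

\begin{proof}
The signs follow from $N>0$. The bounds on $S$ and $N$ follow from $|e_1|\le q^{1/2}$, $|e_2|\le\frac12$ and $M\ge\frac12$. On $\bar I$,
\[
|W|\le|Q|M+\ell(1-7\tau^2)^2,\qquad 1-|Q|M\ge\tfrac12(1-|Q|)+\tfrac12(1-M),
\]
and $1-|Q|\ge A^{-1}(1-7\tau^2)^2$. Since $q_0$ is large, \eqref{eq:gap} follows.
\end{proof}

\subsection{Equations for the profiles}

\begin{lemma}\label{lem:read}
There are an absolute integer $r\ge2$ and finitely many real polynomials $\mathcal E_i$, of degree at most $A$, such that $\mathcal E_i(x,j^{r-1}W)=0$ for every profile $W$.

Conversely, let $\widehat W$ be of class $C^{r-1}$ on an interval $J\subset[-R,R]$, with
\[
|j^{r-1}\widehat W|\le\Lambda,\qquad|\mathcal E_i(x,j^{r-1}\widehat W)|\le\eta,\qquad 0\le\eta\le1\le\Lambda.
\]
Then some profile $W$ has $q\le C\Lambda^A$ and $|\widehat W-W|\le C\Lambda^A\eta$ on $J$. Here $C$ also depends on $R$.
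\end{lemma}

\begin{proof}
Call a function of $x$ and the parameters \emph{readable} if it equals a fixed polynomial in $x$ and finitely many derivatives of $W$ at $x$. Readable functions form an algebra closed under $\partial$.

\emph{Step 1: read the polynomial part.}
The profile is the sum of a polynomial $\Pi$ of degree $15$ and a function annihilated by $\chi(\partial)$. The functions $G=-W^{(16)}$ and $H$ are readable. Apply Cramer's rule to the equations $\partial^i\chi(\partial)G=0$, $0\le i\le31$. It shows that the coefficients of $H\chi$ are readable. Hence so is $H\chi(\partial)\Pi=H\chi(\partial)W$.

Write $H\chi(\partial)=H\chi(0)-D$. The operator $D$ has constant readable coefficients, and $D^{16}\Pi=0$. Applying $\sum_{i=0}^{15}(H\chi(0))^{15-i}D^i$ to $H\chi(\partial)\Pi$, we find that $h\Pi$ is readable.

\emph{Step 2: read the parameters.}
Up to terms of degree at most seven,
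\[
\begin{aligned}
\tfrac{36}{49}h\Pi&=s(s^2-\ell^2)(s^2-\tfrac17\ell^2)^2S^2\\
&=s^{15}-\tfrac97\ell^2s^{13}+2e_1s^{12}+\bigl(2e_2+\tfrac{15}{49}\ell^4\bigr)s^{11}+\cdots .
\end{aligned}
\]
The derivatives of orders $14,13,12,11$ show in turn that $s,\ell^2,e_1,e_2$ are readable. So are $c=x-s$, $q$, $\omega_1$ and $\omega_2$. Next apply to $W$ the operator
\[
\partial^{16}(\partial^2+\omega_2^2)^8(\partial+i\omega_1)^8(\partial-i\omega_1)^7,
\]
and also the operator with the indices exchanged. Up to nonzero absolute constants, the results are $Z_j=\mu_j\zeta_j$, where $\mu_j\ge1$ is a monomial in $q$, $\omega_j$ and $\omega_2^2-\omega_1^2$. Thus $Z_1,Z_2$ are readable.

\emph{Step 3: write the equations.}
Every profile satisfies
\begin{equation}\label{eq:system}
c'=e_1'=e_2'=0,\qquad e_2^2=c(1-c),\qquad Z_j'=i\omega_jZ_j,\qquad |Z_j|^2=\mu_j^2 .
\end{equation}
It also satisfies \eqref{eq:W} with $\zeta_j=Z_j/\mu_j$, which becomes polynomial after multiplication by a power of $qh\mu_1\mu_2$. In these identities, replace $c,e_1,e_2,Z_1,Z_2$ by the polynomials that read them. The real and imaginary parts are the $\mathcal E_i$. Their orders and degrees are bounded independently of $q_0$.

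\emph{Step 4: prove the converse.}
Evaluate the reading polynomials on $\widehat W$. This gives functions $\hat c,\hat e_1,\hat e_2,\widehat Z_j$ bounded by $C\Lambda^A$. By the first two groups of equations in \eqref{eq:system}, the triple $(\hat c,\hat e_1,\hat e_2)$ stays within $C\eta$ of a constant triple with $e_2^2=c(1-c)$. Substituting this constant in the remaining equations causes errors of at most $C\Lambda^A\eta$.

Up to such errors, $e^{-i\omega_jx}\widehat Z_j$ is then a constant of modulus $\mu_j$. Let $\phi_j$ be its argument. The equation coming from \eqref{eq:W} now gives the claim, because $qh\mu_1\mu_2\ge1$.
\end{proof}

\subsection{The polynomial}

Where a function $y$ does not vanish, define
\begin{equation}\label{eq:hat}
\widehat\Phi:=\frac{y'}{my},\qquad
\widehat W:=\frac{2\widehat\Phi}{1+\widehat\Phi^2}=\frac{2myy'}{m^2y^2+y'^2},\qquad
\widehat\Gamma:=\frac{\widehat\Phi^2-1}{\widehat\Phi^2+1}.
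\end{equation}
Then $\widehat W^2+\widehat\Gamma^2=1$ and $\widehat\Phi=\widehat W/(1-\widehat\Gamma)$. For a large absolute integer $n$, the expressions
\begin{equation}\label{eq:P}
P_i(x,j^ry):=y\,(m^2y^2+y'^2)^n\,\mathcal E_i(x,j^{r-1}\widehat W)
\end{equation}
are polynomials of degree at most $A$, divisible by $y$. We set $P:=\sum_iP_i^2$.

\section{Bumps and their estimates}\label{sec:bumps}

Let $W$ be resonant. Then $|W|=1$ at the marked points. By \eqref{eq:gap}, the function $(1-W^2)/(7\tau^2-1)^2$ is analytic and at least $1/A$ on $\bar I$. Put
\[
\Gamma:=(7\tau^2-1)\sqrt{\frac{1-W^2}{(7\tau^2-1)^2}} .
\]
This function equals $-1$ at $c$. It equals $1$ at the two ends of $I$ and nowhere else.

\begin{definition}[Bumps]
The \emph{bump} of $W$ is zero outside $I$, and on $I$ it is given by
\[
b(x):=\exp\Bigl(m\int_c^x\Phi\Bigr),\qquad\Phi:=\frac{W}{1-\Gamma}.
\]
\end{definition}

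Since $W^2+\Gamma^2=1$, we have $2\Phi/(1+\Phi^2)=W$. So every multiple of $b$ satisfies $P=0$ on $I$. Let $d(x)$ be the distance from $x$ to $\R\setminus I$.

\begin{lemma}\label{lem:bump}
There is an absolute constant $A_1\ge1$ such that every bump has the following properties.
\begin{enumerate}
\item[(i)] It increases up to $b(c)=1$ and then decreases. Between the marked points, $b\ge1-m\ell$.
\item[(ii)] $b\ge d^{A_1k}$, and $\liminf b/d^m>0$ at each end of $I$.
\item[(iii)] $b\in C^{2k+2}_c(\R)$, and $|b^{(j)}|\le C(q^{A_1}d)^k$ for $0\le j\le2k+2$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $\Phi$ has the sign of $W$. Between the marked points $\Gamma\le0$, so $|\Phi|\le1$. This gives (i).

On the rest of $I$ we have $\Phi=(1+\Gamma)/W$, and $|W|\ge d/A$ because $N\ge\ell/A$. Hence $|\Phi|\le A/d$ on all of $I$, and $b\ge(d/\ell)^{Am}\ge d^{Am}$. At each end, \eqref{eq:W} gives $|W|/d\to2/a$, where $a=(1+\ell^6S^2/h)^{-1}\in[\frac12,1]$. Thus $|\Phi|=a/d+O(1)$, and $b/d^{ma}$ has a positive limit. This proves (ii).

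For (iii), call a function on $\bar I$ \emph{tame} if its $j$th derivative is at most $C_jq^{A(j+1)}$ for every $j$, uniformly over resonant profiles. The functions $W$ and $N$ are tame. Tameness is preserved by sums and products, and by division by $\tau-\tau_0$ at a zero $\tau_0$. It is also preserved by square roots and reciprocals of functions bounded below by $A^{-1}q^{-A}$. So $\Gamma$ is tame, and so is
\[
(1-\tau^2)\Phi=-\frac{1+\Gamma}{\tau N}.
\]
This has two consequences. First, $|\Phi^{(j)}|\le C_j(q^A/d)^{j+1}$, so that $|b^{(j)}|\le C(q^A/d)^jb$ for $j\le2k+2$. Second, $d|\Phi|\ge\frac13$ when $d\le q^{-A}/C$, so that $b\le\min(1,Cq^Ad)^{m/3}$. As $m/3=4k\ge j+k$, we obtain
\[
|b^{(j)}|\le C(q^A/d)^j(q^Ad)^{j+k}\le C(q^{9A}d)^k .
\]
In particular these derivatives tend to zero at the ends of $I$.
\end{proof}

For $\eps>0$, the excess length of a graph minus $\eps$ times its area is
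\[
\mathcal J(y):=\int\Bigl(\sqrt{1+(y^{(k+1)})^2}-1-\eps y\Bigr)dx .
\]

\begin{lemma}[Best amplitude]\label{lem:amplitude}
Let $k\ge A_1$, and let $\eps$ be small in terms of $k$ and $q_0$. For every bump $b$, the function $B\mapsto\mathcal J(Bb)$ attains its minimum on $\R$ at some $B^*$ with $|B^*|\le1$ and $|B^*b^{(k+1)}|\le1$.
\end{lemma}

\begin{proof}
Suppose $\mathcal J(Bb)\le0$. Put $f=Bb^{(k+1)}$, and let $\mu$ be the mean of $|f|$ on $I$. Repeated integration gives $|B|=\max|Bb|\le(2\ell)^k\|f\|_1$. By Jensen's inequality,
\[
\sqrt{1+\mu^2}-1\le\eps(2\ell)^{k+1}\mu,\qquad\text{so}\qquad\mu\le3\eps(2\ell)^{k+1}.
\]
Hence $|B|\le\|f\|_1\le C\eps q^{-3k}$, and in particular the minimum exists. The Gagliardo--Nirenberg inequality and Lemma~\ref{lem:bump}(iii) give
\[
\|f\|_\infty^{k+2}\le C\|f\|_1^{k+1}\|f^{(k+1)}\|_\infty
\le C\eps^{k+2}q^{-3k(k+1)+A_1k}\le C\eps^{k+2}.\qedhere
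\]
\end{proof}

\section{Approximate solutions and stability}\label{sec:stability}

\subsection{One component}

\begin{proposition}\label{prop:one}
There is an absolute constant $A_0$ with the following property. Let $y\in C^r(\R)$ be supported in $[-R,R]$, with $\|y\|_{C^r}\le R$. Let $\lambda>0$ be small in terms of $k,q_0,R$, and suppose that
\[
|P_i(x,j^ry)|\le\delta\le\lambda^{A_0}\qquad\text{for all $i$ and $x$.}
\]
Let $J$ be a component of $\{|y|>\lambda\}$ with $\max_J|y|\ge\lambda^{1/2}$. Then there is a bump $b$, with interval $I\supset\bar J$ and marked points in $J$, and a number $B\ne0$ such that
\[
\Bigl|\frac{y}{Bb}-1\Bigr|\le\lambda\qquad\text{on }\bar J.
\]
\end{proposition}

\begin{proof}
Here $C$ may depend on $R$. Call a quantity \emph{negligible} if it is at most $C\delta^{1/A}\lambda^{-A}$. Only finitely many such bounds occur. So a large absolute $A_0$ makes each of them smaller than the fixed powers of $\lambda$ with which it is compared. When $\delta=0$, all negligible quantities vanish.

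\emph{Step 1: find a profile.}
On $\bar J$, the functions \eqref{eq:hat} satisfy $|\widehat\Phi|\le C/\lambda$ and $|j^{r-1}\widehat W|\le C\lambda^{-A}$. By \eqref{eq:P}, the values $\mathcal E_i(x,j^{r-1}\widehat W)$ are negligible. Lemma~\ref{lem:read} gives a profile $W$ with $q\le C\lambda^{-A}$ such that $\widehat W-W$ is negligible on $\bar J$.

\emph{Step 2: make it resonant.}
On $J$ the function $\log|y|$ rises and then falls by at least $\frac12\log(1/\lambda)$. For small $\lambda$ there are thus points $x_1<x_2<x_3<x_4$ in $J$ where $\widehat\Phi$ equals $2,1,-1,-2$. There $\widehat W$ equals $\frac45,1,-1,-\frac45$. The sign pattern in Lemma~\ref{lem:profile} forces
\begin{equation}\label{eq:order}
c-\ell<x_1<x_2<c<x_3<x_4<c+\ell .
\end{equation}
Apply \eqref{eq:gap} at $x_2$ and $x_3$. At these points $1-7\tau^2$ and $\zeta_j-1$ are negligible. So $\zeta_j-1$ is negligible at both marked points. Consequently $q$ and $qc$ are at negligible distance from integers, and all five parameters are at negligible distance from those of a resonant profile.

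On $[-R,R]$ the profile depends on its parameters with local Lipschitz constant at most $Cq^A$. We may therefore assume that $W$ is resonant and that $\eta:=\max_{\bar J}|\widehat W-W|$ is negligible. The argument for \eqref{eq:order} applies to the new profile as well.

\emph{Step 3: identify the square root.}
On $\bar J\cap\bar I$ we have $|\widehat\Gamma^2-\Gamma^2|\le2\eta$ and $|\Gamma|\ge|1-7\tau^2|/A$. Remove the two short intervals $|1-7\tau^2|\le A\eta^{1/2}$, with a larger $A$. On them $\Gamma$ is negligible, since it is tame, and hence so is $\widehat\Gamma$. On each of the remaining left, middle and right intervals, $\widehat\Gamma$ has no zero.

Wherever $\widehat\Gamma\ge0$ we have $|\widehat W|\ge1/|\widehat\Phi|\ge\lambda/C$, and so $W\ne0$. As $W(c)=0$, it follows that $\widehat\Gamma<0$ on the middle interval. Since $\widehat\Gamma(x_1)=\widehat\Gamma(x_4)=\frac35$, the points $x_1$ and $x_4$ lie in the left and right intervals. Hence $\widehat\Gamma>0$ on both of these, and the marked points lie in $J$. As $W(c\pm\ell)=0$, neither end of $I$ belongs to $\bar J$. Thus $\bar J\subset I$, and $\widehat\Gamma-\Gamma$ is negligible on $\bar J$.

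\emph{Step 4: integrate.}
We have $1-\widehat\Gamma=2/(1+\widehat\Phi^2)\ge\lambda^2/C$. Therefore
\[
\frac1m\Bigl(\log\frac{|y|}{b}\Bigr)'=\frac{\widehat W}{1-\widehat\Gamma}-\frac{W}{1-\Gamma}
\]
is negligible on $\bar J$. Take $B=y(c)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Part (i) holds by construction. A $C^r$ sum of multiples of disjoint bumps satisfies $P=0$ on each of their intervals. It also does so where it vanishes, since $y_0$ divides $P$.

Conversely, let $y\in C_c^r(\R)$ be a solution, let $J$ be a component of $\{y\ne0\}$, and fix $x_*\in J$. Apply Proposition~\ref{prop:one} with $\delta=0$ to the component of $\{|y|>\lambda\}$ containing $x_*$. As $\lambda\to0$ these components increase to $J$. Only finitely many bumps have intervals longer than a given positive number, so one bump $b$ occurs along a sequence $\lambda\to0$. In the limit $J\subset I$, and $y/b$ is a nonzero constant on $J$. Since $y$ vanishes at the ends of $J$, we have $J=I$.
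\end{proof}

\subsection{All large components at once}

\begin{proposition}[Stability]\label{prop:all}
There is an absolute constant $A_2$ with the following property. Let $y\in C^{k-1,1}(\R)$ be supported in $[-3,3]$, with $|y^{(k)}|\le2$ and $|P_i(x,j^ry)|\le\rho^{A_2}$, where $\rho>0$ is small in terms of $k$ and $q_0$. Then there are finitely many bumps $b_n$ with disjoint intervals, numbers $B_n$ and an open set $U$ such that, for all $n$ and all $j\le2k+2$,
\[
\begin{aligned}
\Bigl|y-\sum B_nb_n\Bigr|&\le C\rho^{A_1+2},&\quad |b_n^{(j)}|&\le C\rho^{-A_1}&\quad&\text{on }U,\\
\Bigl|y-\sum B_nb_n\Bigr|&\le C\rho^{2},& |b_n^{(j)}|&\le C&&\text{outside }U.
\end{aligned}
\]
\end{proposition}

\begin{proof}
Put $\kappa=2+A_1(A_1+5)$, $\lambda=\rho^\kappa$ and $A_2=\kappa A_0$. Let $J_n$ be the components of $\{|y|>\lambda\}$ on which $\max|y|\ge\rho^2$. There are finitely many, by uniform continuity. Let $U$ be their union. Proposition~\ref{prop:one} gives $b_n$, $I_n$ and $B_n$, with $\rho^2/2\le|B_n|\le C$.

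\emph{The intervals are not too short.}
Let $p_n$ be the Taylor polynomial of degree $k-1$ of $y/B_n$ at the centre of $I_n$. Then $|y/B_n-p_n|\le C\ell_n^k/|B_n|$ on $I_n$. By Lemma~\ref{lem:bump}(i),
\[
|p_n-1|\le C\bigl(\ell_n+\lambda+\ell_n^k/|B_n|\bigr)
\]
between the marked points. By equivalence of norms on polynomials in $\tau$ of degree less than $k$, the same bound holds on $I_n$ with a larger $C$. At an end of $J_n$, however, $|y/B_n|\le\frac12$. So either $\ell_n\ge1/C$ or $\ell_n^k\ge|B_n|/C$. In both cases
\begin{equation}\label{eq:long}
\ell_n^k\ge\rho^2/C,\qquad q_n^k\le C/\rho .
\end{equation}

\emph{The tails are short.}
By monotonicity, $|B_n|b_n\le2\lambda$ on $I_n\setminus J_n$. Lemma~\ref{lem:bump}(ii) then gives
\begin{equation}\label{eq:tails}
d^k\le C\rho^{A_1+5}\qquad\text{on }I_n\setminus J_n .
\end{equation}
The bounds on $b_n^{(j)}$ follow from \eqref{eq:long}, \eqref{eq:tails} and Lemma~\ref{lem:bump}(iii).

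\emph{The intervals are disjoint.}
For $n\ne n'$, the intersection $I_n\cap I_{n'}$ is covered by $I_n\setminus J_n$ and $I_{n'}\setminus J_{n'}$. By \eqref{eq:tails}, its length is at most $C\rho^{5/k}$. If it is nonempty, its ends are distinct fractions with denominators $q_n^3$ or $q_{n'}^3$. Its length is then at least $\ell_n\ell_{n'}\ge\rho^{4/k}/C$, which is impossible for small $\rho$.

It follows that $|y-\sum B_nb_n|$ is at most $C\lambda$ on $U$ and at most $\rho^2+2\lambda$ elsewhere.
\end{proof}

\subsection{Dense selections and time-optimal trajectories}\label{sec:control}

\begin{lemma}\label{lem:cantor}
Let $y\in C^r_c(\R)$ satisfy $P(x,j^ry)=0$, and suppose that $\{y\ne0\}$ is dense in $[0,1]$. Then $K:=\{x\in(0,1):y(x)=0\}$ has measure at least $1-\sigma$. Every neighbourhood of a point of $K$ contains a component of $\{y\ne0\}$, and $y$ is not $C^m$ on that neighbourhood.
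\end{lemma}

\begin{proof}
The measure bound follows from Theorem~\ref{thm:A} and the choice of $q_0$.

The ends $(pq^2\pm1)/q^3$ of $I_{p,q}$ are in lowest terms. If a right end equalled a left end, the two intervals would have the same $q$, and $q^2$ would divide $2$. So no two of the intervals abut. Every end of a component of $\{y\ne0\}$ is therefore a limit of other zeros of $y$.

By density, an open interval around a point of $K$ contains such an end $x_*\in(0,1)$. Between $x_*$ and a nearby zero it contains a whole component. If $y$ were $C^m$ near $x_*$, its derivatives up to order $m$ would vanish there, by Rolle's theorem. Then $y=o(|x-x_*|^m)$, contrary to Lemma~\ref{lem:bump}(ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Consider the trajectories of \eqref{eq:affine} from $w_0$ to the line
\[
x=1+\sigma,\qquad y_0=\dots=y_k=z_2=0.
\]
Since $\dot x=1$, they all take time $T=1+2\sigma$, so they are time-optimal. Since $P\ge0$, they are exactly the graphs of the solutions $y\in C^{k,1}(\R)$ of $P=0$ that are supported in $[-\sigma,1+\sigma]$ and satisfy $|y^{(k+1)}|\le1$. This set of functions contains $0$ and is compact in $C^k$. So $z_1(T)=\int y$ attains a maximum on it. Let $w_1$ be the corresponding point of the line.

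Let $y$ describe any trajectory from $w_0$ to $w_1$. If $y$ vanished on an open subinterval of $(0,1)$, we could add a small positive multiple of a bump supported there and increase $\int y$. So Lemma~\ref{lem:cantor} applies. On each component of $\{y\ne0\}$ the control $v=y^{(k+1)}$ has $\max|v|=1$, since otherwise the coefficient of that bump could be increased. On the other hand, $v\to0$ at the ends of the component.

Thus $v$ has essential oscillation at least $1$ in every neighbourhood of every point of $K$. Hence $|\Sing_1(\gamma)|\ge1-\sigma\ge(1-3\sigma)T$.
\end{proof}

\section{Choice of the target and proof of Theorem~\ref{thm:C}}\label{sec:final}

Fix an integer $k\ge A_1$ with $(k-r)/3>A_2$. This is possible because $r$, $A_1$ and $A_2$ do not depend on $k$. The choice fixes $m=12k$ and the step $s_0$ of Lemma~\ref{lem:carnot}, independently of $\sigma$. For small $\eps>0$ let
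\[
\Sigma:=\{y_0=\dots=y_k=z_2=0,\ \ x+\eps z_1=1+\sigma\},\qquad L:=1+2\sigma .
\]
Following the graph of the zero function from $w_0$, one reaches $\Sigma$ with length $L$. Taking a bump increases $z_1$ and so brings the target closer. The constants $C$ below do not depend on $\eps$.

\begin{proposition}[No backtracking]\label{prop:monotone}
If $\eps$ is small enough, every shortest horizontal curve from $w_0$ to $\Sigma$ has $u\ge0$ almost everywhere and ends at a point with $x\ge1+3\sigma/4$.
\end{proposition}

\begin{proof}
Parametrise the curve by arclength on $[0,T]$, where $T\le L$. Then $|z_1(T)|\le C$, so $x(T)\ge1+3\sigma/4$ for small $\eps$. Let $\rho$ and $y$ be as in Lemma~\ref{lem:straight}. We have
\begin{equation}\label{eq:span}
x(T)-x(0)=L-\eps\int y,
\end{equation}
and $L\ge\int|u|\,dt=x(T)-x(0)+2\rho$. Hence $\rho\le C\eps$. Suppose that $\rho>0$.

\emph{Step 1: build a competitor.}
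By Lemma~\ref{lem:straight}(iii) and the choice of $k$, Proposition~\ref{prop:all} applies to $y$ when $\eps$ is small. It gives $b_n$, $B_n$ and $U$. With the amplitudes of Lemma~\ref{lem:amplitude}, put
\[
\bar y:=\sum_nB_n^*b_n,\qquad f:=\bar y^{(k+1)},\qquad\theta:=\arctan f,\qquad
E:=(-1)^{k+1}(\sin\theta)^{(k+1)}-\eps .
\]
Then $|f|\le1$. Stationarity of $\mathcal J(Bb_n)$ at $B_n^*$ says that
\begin{equation}\label{eq:stationary}
\int Eb_n=0\qquad\text{for every }n.
\end{equation}
The graph of $\bar y$ reaches $\Sigma$ at $x=1+\sigma-\eps\int\bar y$, which lies to the right of all the bumps. Its length is $L+\mathcal J(\bar y)$. Using $\sqrt{1+f^2}=\cos\theta+f\sin\theta$, integration by parts and \eqref{eq:stationary}, we get
\begin{equation}\label{eq:upper}
T\le L+\mathcal J(\bar y)=L-\int(1-\cos\theta).
\end{equation}

\emph{Step 2: bound the length from below.}
Since $u^2+v^2=1$ and $\cos\theta\ge\frac12$,
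\[
1\ge u\cos\theta(x)+v\sin\theta(x)+\tfrac12\max(-u,0).
\]
Integrate along the curve, and use \eqref{eq:span} and Lemma~\ref{lem:straight}(iv). This gives
\[
T\ge L-\int(1-\cos\theta)+\int Ey+\frac\rho2 .
\]
Together with \eqref{eq:stationary} and \eqref{eq:upper}, it yields
\begin{equation}\label{eq:key}
\frac\rho2\le\int_{-3}^3|E|\,\Bigl|y-\sum_nB_nb_n\Bigr|\,dx .
\end{equation}

\emph{Step 3: estimate the gain.}
The derivative $(\sin\theta)^{(k+1)}$ is a sum of terms $F(f)\prod_lf^{(j_l)}$, with $F$ smooth and $\sum_lj_l=k+1$. Outside $U$ all these factors are bounded, by Proposition~\ref{prop:all}, so $|E|\le C$ there. As $|f|\le1$, the Landau--Kolmogorov inequality gives $\|f^{(j)}\|_\infty\le C\|f^{(k+1)}\|_\infty^{j/(k+1)}$. Hence, everywhere,
\[
|E|\le C\bigl(1+\|f^{(k+1)}\|_\infty\bigr)\le C\rho^{-A_1}.
\]
By Proposition~\ref{prop:all}, the integrand in \eqref{eq:key} is at most $C\rho^2$, both on $U$ and outside it. So $\rho\ge1/C$. This contradicts $\rho\le C\eps$ for small $\eps$.
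\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Fix $\eps$ as in Proposition~\ref{prop:monotone}, and take $g$ and $\pr$ from Lemma~\ref{lem:carnot}. Since $w_0\notin\Sigma$, we have $g\ne1$. Composition with $\pr$ cannot enlarge the singular set of a curve. It is therefore enough to prove the estimate for an arbitrary shortest curve $\gamma:[0,T]\to\R^{k+4}$ from $w_0$ to $\Sigma$, parametrised by arclength.

We have $\rho=0$. By Lemma~\ref{lem:straight}, the function $y$ satisfies $P(x,j^ry)=0$, and $y_j(t)=y^{(j)}(x(t))$ for $j<k$. Over an open subinterval of $[x(0),x(T)]$ on which $y$ vanishes, $z_1$ and $z_2$ are constant and $y_ku=\dot y_{k-1}=0$. So above a dense subset of such an interval, $\gamma$ passes through points with $y_0=\dots=y_k=0$. Call these \emph{rest points}. By Theorem~\ref{thm:A}, $y$ vanishes for $x>1+\sigma/4$. Hence there is a rest point $w_*$ with $1+\sigma/4<x<1+\sigma/2$.

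We claim that $\{y\ne0\}$ is dense in $[0,1]$. Otherwise there are two rest points between which $y$ vanishes, and a bump $b$ supported between them. Replace that part of $\gamma$ by the graph of $Bb$, with $B>0$ small. This translates the rest of the curve by $B\int b$ in the coordinate $z_1$ and leaves $z_2$ unchanged. From the translate of $w_*$, follow the graph of zero. The new curve reaches $\Sigma$ at $x=x(T)-\eps B\int b$. Its length is at most
\[
T+\mathcal J(Bb)=T-\eps B\int b+O(B^2)<T,
\]
a contradiction.

So Lemma~\ref{lem:cantor} applies. Let $\mathcal T$ be the set of times at which $x(t)\in K$ and $\dot x(t)$ exists and is positive. Suppose $\gamma$ were $C^m$ near some $t\in\mathcal T$. By the inverse function theorem, $y$ would be $C^m$ near $x(t)$, which the lemma excludes. Thus $\mathcal T\subset\Sing_m(\gamma)$. Since $x$ is nondecreasing and $\dot x\le1$,
\[
|\Sing_m(\gamma)|\ge\int_{\mathcal T}\dot x\,dt=|K|\ge1-\sigma\ge(1-3\sigma)T.\qedhere
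\]
\end{proof}

\begin{thebibliography}{99}

\bibitem{Agr} A.~A. Agrachev, \emph{Some open problems}, in Geometric Control Theory and Sub-Riemannian Geometry, Springer INdAM Ser. 5, Springer, 2014, 1--13.

\bibitem{BFPR} A. Belotto da Silva, A. Figalli, A. Parusi\'nski and L. Rifford, \emph{Strong Sard conjecture and regularity of singular minimizing geodesics for analytic sub-Riemannian structures in dimension 3}, Invent. Math. 229 (2022), 395--448.

\bibitem{BS} F. Boarotto and M. Sigalotti, \emph{Time-optimal trajectories of generic control-affine systems have at worst iterated Fuller singularities}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 36 (2019), 327--346.

\bibitem{CLN} N. Cavallucci, E. Le Donne and S. Nicolussi Golo, \emph{Carnot geodesics with H\"older controls}, arXiv:2610.38481.

\bibitem{CJMRSSS} Y. Chitour, F. Jean, R. Monti, L. Rifford, L. Sacchelli, M. Sigalotti and A. Socionovo, \emph{Not all sub-Riemannian minimizing geodesics are smooth}, arXiv:2501.18920.

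\bibitem{Fuller} A.~T. Fuller, \emph{Study of an optimum non-linear control system}, J. Electronics Control 15 (1963), 63--71.

\bibitem{HL} E. Hakavuori and E. Le Donne, \emph{Non-minimality of corners in subriemannian geometry}, Invent. Math. 206 (2016), 693--704.

\bibitem{Kupka} I. Kupka, \emph{Counterexample to the Morse--Sard theorem in the case of infinite-dimensional manifolds}, Proc. Amer. Math. Soc. 16 (1965), 954--957.

\bibitem{LRT} A. Lerario, L. Rizzi and D. Tiberio, \emph{A sub-Riemannian endpoint map with no regular values}, arXiv:2609.05991.

\bibitem{RSS} T. Rossi, A.~J.~A. Schiavoni Piazza and A. Socionovo, \emph{Interior singularity and branching of geodesics in real-analytic sub-Riemannian manifolds}, arXiv:2603.23068.

\bibitem{Rubel} L.~A. Rubel, \emph{A universal differential equation}, Bull. Amer. Math. Soc. (N.S.) 4 (1981), 345--349.

\bibitem{S86} H.~J. Sussmann, \emph{A weak regularity theorem for real analytic optimal control problems}, Rev. Mat. Iberoamericana 2 (1986), 307--317.

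\bibitem{S14} H.~J. Sussmann, \emph{A regularity theorem for minimizers of real-analytic subriemannian metrics}, Proc. 53rd IEEE Conference on Decision and Control, 2014, 4801--4806.

\bibitem{WZ} B. Wang and I. Zelenko, \emph{An equiregular counterexample to the Sard conjecture for sub-Riemannian endpoint maps}, arXiv:2610.24080.

\end{thebibliography}

\end{document}
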